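# The Mott gap and the ground state of the one-dimensional Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the half-filled Hubbard chain has a positive charge gap for every repulsion $U>0$, with the value predicted by Lieb and Wu in 1968. We prove their formula for the ground-state energy at every filling and magnetization, with an error bounded independently of the length. We also obtain the conformal $1/L$ correction at half filling. The method adapts Avila's positivity and contraction analysis of Voros's quantization scheme.

## 1. Results

On a ring of $L\ge3$ sites let

$$H=-\sum_{x=1}^L\sum_{\eta=\uparrow,\downarrow}\big(c^\dagger_{x+1,\eta}c_{x,\eta}+\text{h.c.}\big)+U\sum_{x=1}^L n_{x\uparrow}n_{x\downarrow},\qquad c_{L+1,\eta}=\tau_\eta c_{1,\eta},\quad|\tau_\eta|=1 .$$

Fix $U>0$ and put $u=U/4$, $\kappa=\pi/2u$. Constants $c,C>0$ depend only on $U$ unless stated otherwise.

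Consider $N$ electrons, $M$ of them with spin down. By spin flip and particle–hole symmetry it suffices to treat $1\le N\le L$ and $0\le M\le N/2$. Let $E_L(N,M)$ be the lowest energy in this sector for the *natural* boundary condition

$$\tau_\uparrow=(-1)^{N-M-1},\qquad \tau_\downarrow=(-1)^{M-1}.$$

This condition is periodic when $M$ and $N-M$ are odd. Any other choice of $\tau$ changes the energy by at most $\pi^2/L$ (Lemma 1). Let $E_L^{\rm per}(N)$ be the lowest energy of $N$ electrons on the periodic ring.

With $\mathbf J_\nu,\mathbf I_\nu$ denoting Bessel functions, set

$$\Delta=\frac{16}{U}\int_1^\infty\frac{\sqrt{y^2-1}}{\sinh\kappa y}\,dy>0,\qquad e_1=-4\int_0^\infty\frac{\mathbf J_0(\omega)\mathbf J_1(\omega)}{\omega(1+e^{2u\omega})}\,d\omega,\qquad v=\frac{2\mathbf I_1(\kappa)}{\mathbf I_0(\kappa)} .$$

**Theorem 1 (Mott gap).** *For every $U>0$,*

$$E_L^{\rm per}(L+1)+E_L^{\rm per}(L-1)-2E_L^{\rm per}(L)=\Delta+O(1/L).$$

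*Moreover, the energy density $e(n)=\lim_{L\to\infty,\,N/L\to n}E_L^{\rm per}(N)/L$ has a corner at half filling:*

$$e(n)=e_1+\tfrac U2(n-1)+\tfrac\Delta2|n-1|+O(|n-1|^3).$$

Let $K_j(x)=\frac1\pi\frac{ju}{(ju)^2+x^2}$. For $0<n\le1$ and $0\le m\le n/2$, the Lieb–Wu integral equations are

$$\begin{aligned}\rho(k)&=\frac1{2\pi}+\cos k\int_{-B}^BK_1(\sin k-y)\sigma(y)\,dy,&\int_{-Q}^Q\rho&=n,\\ \sigma(x)&=\int_{-Q}^QK_1(x-\sin k)\rho(k)\,dk-\int_{-B}^BK_2(x-y)\sigma(y)\,dy,\qquad&\int_{-B}^B\sigma&=m.\end{aligned}\tag{1}$$

The unknowns are $Q\in(0,\pi]$, $B\in[0,\infty]$, and even nonnegative densities $\rho$ on $[-Q,Q]$ and $\sigma$ on $[-B,B]$. Evenness and positivity are in fact automatic [LW03].

With $\theta(x)=2\arctan x$, the finite Lieb–Wu equations are

$$\begin{aligned}Lk_j+\sum_{\alpha=1}^M\theta\Big(\frac{\sin k_j-\Lambda_\alpha}u\Big)&=2\pi I_j,& I_j&=j-\tfrac{N+1}2,\\ \sum_{j=1}^N\theta\Big(\frac{\Lambda_\alpha-\sin k_j}u\Big)-\sum_{\beta=1}^M\theta\Big(\frac{\Lambda_\alpha-\Lambda_\beta}{2u}\Big)&=2\pi J_\alpha,\qquad& J_\alpha&=\alpha-\tfrac{M+1}2 .\end{aligned}\tag{2}$$

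Call a solution *admissible* if $-\pi<k_1<\dots<k_N<\pi$, $\Lambda_1<\dots<\Lambda_M$, and both sets are symmetric about $0$.

**Theorem 2 (all fillings and magnetizations).**

(a) *For each $(n,m)$, system (1) has exactly one solution $(Q,B,\rho,\sigma)$. The function $e(n,m)=-2\int_{-Q}^Q\rho(k)\cos k\,dk$ is Lipschitz.*

(b) *Let $n=N/L$ and $m=M/L$. For every admissible solution and every interval $A$,*

$$\Big|\#\{j:k_j\in A\}-L\int_{A\cap[-Q,Q]}\rho\Big|+\Big|\#\{\alpha:\Lambda_\alpha\in A\}-L\int_{A\cap[-B,B]}\sigma\Big|\le C .$$

(c) *For all $L,N,M$ as above, $|E_L(N,M)-L\,e(N/L,M/L)|\le C$.*

**Theorem 3 (finite-size correction).** *Fix $h\in\{0,1\}$ and $d\ge0$. Let $N=L-h$, and suppose $M=N/2-d$ is an integer. Then, as $L\to\infty$,*

$$E_L(N,M)=Le_1-h\,\frac{U-\Delta}2+\frac{\pi v}{L}\Big(d^2-\frac16\Big)+O\Big(\frac1{L\log L}\Big).$$

The term $-\pi v/6L$ is the one predicted by conformal field theory with central charge $1$.

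### Previous results and what is new

Lieb and Wu [LW68] derived (1), $e_1$ and the gap. The form of $\Delta$ above is due to Ovchinnikov [O]. These derivations assume that a real solution of (2) describes the ground state and that its roots condense on intervals. In [LW03], Lieb and Wu analyzed (1) rigorously for given $Q,B$. They did not derive it from the Hamiltonian, and they left open the uniqueness of $Q,B$ at nonzero magnetization.

The best rigorous result I know is Goldbaum's [G]. For $M$ and $N-M$ odd, he constructed ordered real solutions of (2) and identified the ground state by the continuation method of Yang and Yang [YY]. His passage to the thermodynamic limit uses weak compactness and concentrates on half filling, where he obtains the energy density $e_1$. This determines the energy up to $o(L)$, whereas the gap is a difference of order one.

For the XXZ chain, which has a single family of roots, condensation was proved in [DS, Koz, DKKMT], with asymptotic expansions in [Koz]. The renormalization-group results [BFM] for the Hubbard chain require small $U$ and exclude half filling. The conformal correction at half filling was predicted by Woynarovich and Eckle [WE].

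Thus the formulas above are known predictions, and the new contribution is their proof from the Hamiltonian. To my knowledge, there was no earlier proof of the gap for all $U>0$, of Theorem 2, or of Theorem 3.

We need the identification of the ground state for all parities, so we prove it independently in Section 6.

**Proposition 4.** *For all $L,N,M$ as above and all $U>0$, some admissible solution of (2) satisfies $E_L(N,M)=-2\sum_j\cos k_j$.*

Uniqueness of the admissible solution at finite $L$ is neither claimed nor needed.

### Method

Avila [A] treats a system of arctangent quantization conditions as a discretization of a linear operator with a positive kernel of mass one. Positivity survives the discretization and gives a priori bounds. The mass-one property gives nonexpansion in the supremum norm, which becomes strict for perturbations that vanish at infinity.

The Lieb–Wu equations are not order preserving, because the spin roots repel one another and the sine is not monotone. However, after the resolvent transformation used in [YY, LW03] for the linear equations, they are controlled by two positive kernels of mass $\frac12$ each. We prove a maximum principle at finite $L$ (Section 3). It shows that every admissible solution is an approximate fixed point of a contraction (Section 4).

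## 2. Preliminaries

**Lemma 1.** *For the natural boundary condition and any $U\ge0$, the ground state is simple. It has strictly positive coefficients in the standard basis, in which the up-spin creation operators stand first and each species is ordered by site. For any other $\tau$, the lowest energy lies in $[E_L(N,M),\,E_L(N,M)+\pi^2/L]$.*

*Proof.* The natural $\tau_\eta$ cancels the fermionic sign of a hop across the boundary. So $H$ is irreducible with nonpositive off-diagonal entries, and the Perron–Frobenius theorem applies.

Changing $\tau$ changes only the phases of these entries, which gives the lower bound. For the upper bound, use Bloch's twist argument: spread the extra phases $\vartheta_\eta\in[-\pi,\pi]$ evenly over the bonds by a gauge transformation, and take the real natural ground state as a trial state. The kinetic energy of species $\eta$ is multiplied by $\cos(\vartheta_\eta/L)$. The cost is at most $2N\cdot\pi^2/2L^2$. ∎

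Define

$$s(x)=\frac1{4u\cosh\kappa x},\qquad R=s*K_1 .$$

The Fourier transforms of $K_j$, $s$, $R$ are $e^{-ju|\omega|}$, $(2\cosh u\omega)^{-1}$ and $(1+e^{2u|\omega|})^{-1}$. Hence

$$\int s=\int R=\tfrac12,\qquad s+s*K_2=K_1,\qquad R+R*K_2=K_2,\qquad R*K_1=K_1-s.\tag{3}$$

Both $s$ and $R$ are smooth, positive, even, and decreasing on $[0,\infty)$. For each $j\ge1$, $R^{(j)}(x)=O(|x|^{-3})$.

Let $t(x)=(2\pi\sqrt{1-x^2})^{-1}$ and $w(x)=4\sqrt{1-x^2}$ on $(-1,1)$, both extended by zero. Put

$$f_0(x)=2(R*t)(x)=\frac1{2\pi}\int_{-\pi}^\pi R(x-\sin k)\,dk,\qquad \mu=2-(R*w)(0).$$

Fourier transformation gives $e_1=-\frac1{2\pi}\int_{-\pi}^\pi(R*w)(\sin k)\,dk$. The next facts are classical [O, LW03]; we include a short proof.

**Lemma 2.** *We have $f_0<t$ on $(-1,1)$, and $\mu=(U-\Delta)/2$.*

*Proof.* For $|x|<1$ and $j\ge0$, with $K_0=\delta$, the Poisson and Cauchy formulas give

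$$(K_{2j}*t)(x)=\frac1{2\pi}\operatorname{Re}\big(1-(x+2iju)^2\big)^{-1/2}=\frac1{2\pi^2}\int_{|y|>1}\frac{|y-x|}{(y-x)^2+4j^2u^2}\,\frac{dy}{\sqrt{y^2-1}} .$$

By (3), $R=\sum_{j\ge1}(-1)^{j+1}K_{2j}$ uniformly. Also $\sum_{j\in\mathbb Z}(-1)^ja/(a^2+4j^2u^2)=\kappa/\sinh\kappa a$, and the symmetric partial sums are dominated by the term $j=0$. Therefore

$$t(x)-f_0(x)=\frac1{4\pi u}\int_{|y|>1}\frac{dy}{\sqrt{y^2-1}\,\sinh\kappa|y-x|}>0 .$$

Take $x=0$, replace $u$ by $u/\ell$, and rescale:

$$1-2\ell\int_{-\ell}^\ell\frac{R(x)\,dx}{\sqrt{\ell^2-x^2}}=\frac\ell u\int_\ell^\infty\frac{dy}{\sqrt{y^2-\ell^2}\,\sinh\kappa y}.$$

Integrate over $0<\ell<1$ and use $\int_0^\infty y\,dy/\sinh\kappa y=u^2$. This gives $\mu/2=u-\Delta/4$. ∎

## 3. A maximum principle at finite size

Fix an admissible solution. Let $G,S,F$ be the odd primitives, with midpoint values at jumps, of the measures

$$dG=\sum_j\delta_{k_j},\qquad dS=\sum_j\delta_{\sin k_j},\qquad dF=\sum_\alpha\delta_{\Lambda_\alpha}.$$

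Define

$$\varphi=K_1*F,\qquad Y(k)=\frac{Lk}{2\pi}+\varphi(\sin k),\qquad Z=K_1*S-K_2*F,\qquad W=Z-F.\tag{4}$$

All these functions are odd. Equations (2) say that $Y(k_j)=I_j$ and $Z(\Lambda_\alpha)=J_\alpha$. Convolving $W=K_1*S-F-K_2*F$ with $s$ and with $R$, and using (3), gives the exact identities

$$\boxed{\ \varphi=R*S-s*W,\qquad Z=s*S+R*W.\ }\tag{5}$$

We do not assume that $Y$ or $Z$ is monotone. Below, $\|\cdot\|$ is the supremum norm and $y_\pm=\max(\pm y,0)$.

**Lemma 3.** *Let $X$ and $g\ge0$ be $C^1$ on an interval containing $x_1<\dots<x_r$. Suppose $X(x_{j+1})-X(x_j)=1$ for all $j<r$. Then*

$$\sum_jg(x_j)\le\int g\,(X')_++\sup g+\int|g'| .$$

*Proof.* On $A=[x_j,x_{j+1}]$ we have $\int_A(X')_+\ge1$. So

$$g(x_j)\le\min_Ag+\int_A|g'|\le\int_Ag\,(X')_++\int_A|g'|.$$

Sum over $j<r$, and bound $g(x_r)$ by $\sup g$. ∎

**Lemma 4.** *There are $c,C_1>0$ such that, everywhere,*

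$$Z'\ge s*dS-C_1,\qquad Y'\ge cL-C_1 .$$

*Proof.* Apply Lemma 3 to $Z$, with $g=R(x-\cdot)$ and with $g=s(x-\cdot)$. Since $dW=Z'dx-dF$, we get

$$R*dW\ge-\tfrac12\|(Z')_-\|-C,\qquad s*dW\ge-\tfrac12\|(Z')_-\|-C .$$

By (5), $Z'=s*dS+R*dW$. Hence $\|(Z')_-\|\le\frac12\|(Z')_-\|+C$. This norm is finite, so it is at most $2C$. This proves the first inequality. By (5) it also gives

$$0\le\varphi'\le R*dS+C .$$

Next apply Lemma 3 to $Y$ on $[-\pi,\pi]$, with $g(k)=R(x-\sin k)$:

$$(R*dS)(x)\le\int_{-\pi}^\pi R(x-\sin k)\big(Y'(k)+(Y'(k))_-\big)\,dk+C .$$

The term containing $Y'$ equals $Lf_0(x)$, because $\cos k$ times a function of $\sin k$ integrates to zero.

The derivative $Y'$ can be negative only where $\cos k<0$, and there $Y'=|\cos k|\,(Lt-\varphi')(\sin k)$. So the other term equals $(R*D)(x)$, where $D=(\varphi'-Lt)_+\mathbf 1_{(-1,1)}$. Thus

$$\varphi'\le Lf_0+\tfrac12\|D\|+C .$$

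Since $f_0<t$ on $(-1,1)$, it follows that $\|D\|\le\frac12\|D\|+C$. Hence $\varphi'\le Lf_0+C$.

By Lemma 2 and compactness, $\sqrt{1-x^2}\,f_0(x)\le\frac1{2\pi}-c$ on $[-1,1]$. The bound on $Y'$ follows. ∎

Write $[y]_r=\max(-r,\min(y,r))$.

**Lemma 5.** *We have*

$$\sup_{[-\pi,\pi]}|G-[Y]_{N/2}|\le C,\qquad\|F-[Z]_{M/2}\|\le C,\qquad\|W\|\le C+\tfrac N2-M .$$

*Proof.* For large $L$, Lemma 4 shows that $Y$ is increasing, so the first bound holds with $C=\frac12$. For bounded $L$ it is trivial. The other two bounds are trivial for bounded $N$, so let $N$ be large.

We have $c_1Ne^{-\kappa|x|}\le s*dS\le CNe^{-\kappa|x|}$. Define $x_0>0$ by $c_1Ne^{-\kappa x_0}=2C_1$. Since $(s*S)(\infty)=N/4$,

$$Z'(x)\ge\tfrac12c_1Ne^{-\kappa|x|}\quad(|x|\le x_0),\qquad 0\le\tfrac N4-(s*S)(x)\le C\quad(x\ge x_0).\tag{6}$$

Let $b$ be the largest $\Lambda_\alpha$ in $[0,x_0]$, or $0$ if there is none. Since $Z$ increases on $[-x_0,x_0]$, we have $|W|\le\frac12$ on $[0,b]$ and $W\ge-\frac12$ on $[0,x_0]$.

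For $x\ge x_0$, we use (5), (6) and $F\le M/2\le N/4$ to get

$$W=s*S-F+R*W\ge-C+R*W .$$

Since $W$ is odd, for $x\ge0$ we have

$$(R*W)(x)=\int_0^\infty\big(R(x-y)-R(x+y)\big)W(y)\,dy .$$

This kernel is nonnegative and has mass at most $\frac12$. Hence $\sup_{x>0}W_-\le C+\frac12\sup_{x>0}W_-$. Consequently

$$W\ge-C\quad\text{and}\quad Z\ge s*S-C\qquad\text{on }[0,\infty).\tag{7}$$

We claim that $F\ge M/2-C$ on $(b,\infty)$. If no root exceeds $x_0$, then $F=M/2$ there. Otherwise let $\Lambda_\alpha$ be the first root beyond $x_0$. On $(b,\infty)$, by (6) and (7),

$$F\ge J_\alpha-\tfrac12=Z(\Lambda_\alpha)-\tfrac12\ge N/4-C,$$

which proves the claim.

On $(b,\infty)$ we now have $F-C\le\min(Z,M/2)\le F+C$. Together with $|W|\le\frac12$ on $[0,b]$, this gives the second bound.

Finally, $W\le N/4-M/2+C+\frac12\|W\|$ on $(b,\infty)$. Together with (7), this gives the third bound. ∎

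## 4. The contraction and the proof of Theorem 2

For $x>0$ put $a(x)=\frac1{2\pi}\arcsin\min(x,1)$. Define a map $\mathcal T=\mathcal T_{n,m}$ on pairs of odd $L^\infty$ functions by the following formula for $x>0$, where $\operatorname{med}$ is the median:

$$\mathcal T(S,W)=\Big(\operatorname{med}\big\{2a-\tfrac{1-n}2,\ \ a+R*S-s*W,\ \ \tfrac n2\big\},\quad\big(s*S+R*W-\tfrac m2\big)_+\Big).$$

The unknown endpoints $Q,B$ do not appear in this map. We give pairs the norm $\max(\|S\|,\|W\|)$.

**Lemma 6.** *The map $\mathcal T$ has a unique fixed point $X_*=(S_*,W_*)$. It is Lipschitz in $(n,m)$, and $\|X-X_*\|\le C\|X-\mathcal TX\|$ for all $X$.*

*Proof.* Since $\int R+\int s=1$, the map $\mathcal T$ is $1$-Lipschitz. For $x\ge1$ the first and third entries of the median both equal $n/2$. So the first components of two pairs in the range of $\mathcal T$ differ only on $[-1,1]$.

The kernels are symmetric decreasing. Hence on its range $\mathcal T$ has Lipschitz constant at most

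$$q=\tfrac12+\max\Big(\int_{-1}^1R,\ \int_{-1}^1s\Big)<1 .$$

Thus $\mathcal T^2$ is a $q$-contraction. This gives the fixed point and the estimate, with $C=2/(1-q)$. Lipschitz dependence follows because $\mathcal T_{n,m}X$ is Lipschitz in $(n,m)$, uniformly in $X$. ∎

**Admissible solutions are almost fixed.** Let $n=N/L$ and $m=M/L$. For $0<x<1$,

$$S(x)=G(\arcsin x)+\tfrac N2-G(\pi-\arcsin x).\tag{8}$$

Also $Y(\arcsin x)=La+\varphi$ and $Y(\pi-\arcsin x)=\frac L2-La+\varphi$, and both are nonnegative. By Lemma 5,

$$\begin{aligned}S&=\min\big(La+\varphi,\tfrac N2\big)+\big(La-\varphi-\tfrac{L-N}2\big)_++O(1)\\&=\operatorname{med}\big\{2La-\tfrac{L-N}2,\ La+\varphi,\ \tfrac N2\big\}+O(1).\end{aligned}$$

For $x>1$, both $S$ and this median equal $N/2$. Lemma 5 and (7) also give $W=(Z-M/2)_++O(1)$ for $x>0$.

By (5), the pair $X=(S,W)/L$ therefore satisfies $\|X-\mathcal TX\|\le C/L$. Lemma 6 yields

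$$\|S-LS_*\|+\|W-LW_*\|\le C.\tag{9}$$

Define $\varphi_*,Z_*$ from $X_*$ by (5), and put $Y_*(k)=k/2\pi+\varphi_*(\sin k)$. The kernels and their derivatives are integrable, so (9) gives

$$\|\varphi-L\varphi_*\|_{C^1}+\|Z-LZ_*\|_{C^1}\le C.$$

Lemma 5 then gives

$$|G-L[Y_*]_{n/2}|\le C,\qquad|F-L[Z_*]_{m/2}|\le C.\tag{10}$$

**Existence in (a).** Given any $(n,m)$, use Proposition 4 to choose admissible solutions with $L\to\infty$, $N/L\to n$ and $M/L\to m$. By the preceding estimates and the Lipschitz dependence of $X_*$, the functions $Y/L$ and $Z/L$ converge in $C^1$ to $Y_*$ and $Z_*$.

Lemma 4 gives $Y_*'\ge c$ and $Z_*'\ge c_1ne^{-\kappa|x|}$. Moreover $Y_*(\pi)=\frac12$ and $Z_*(\infty)=\frac{n-m}2\ge\frac m2$. So there are unique $Q\in(0,\pi]$ and $B\in[0,\infty]$ with

$$Y_*(Q)=n/2,\qquad Z_*(B)=m/2.\tag{11}$$

Divide (4) and (8) by $L$, pass to the limit using (10), and differentiate. We obtain (1) with $\rho=Y_*'$ and $\sigma=Z_*'$.

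**Uniqueness in (a).** Take any solution of (1), and extend $\rho,\sigma$ by the right-hand sides. Put $dG=\rho\mathbf 1_{[-Q,Q]}dk$ and $dF=\sigma\mathbf 1_{[-B,B]}dx$. Let $dS$ be the image of $dG$ under the sine. Use definitions (4) with $L=1$. Then $Y'=\rho$ and $Z'=\sigma$, and (5) holds.

Here $dG\le(Y')_+dk$ and $dF\le(Z')_+dx$. These inequalities replace Lemma 3, with no error term. The proof of Lemma 4 therefore applies with all additive constants equal to zero. It gives $Y'>0$ and $Z'>0$ everywhere.

Hence $G=[Y]_{n/2}$ and $F=[Z]_{m/2}$ exactly. The computation following (8) shows that $(S,W)$ is a fixed point of $\mathcal T$. Thus $Y=Y_*$ and $Z=Z_*$, and (11) determines $Q$ and $B$.

**Conclusion.** Part (b) is (10). Part (c) follows from Proposition 4 and (10), by integrating $-2\int\cos k\,dG$ by parts. The same integration by parts, with Lemma 6, shows that $e(n,m)$ is Lipschitz. ∎

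## 5. Half filling

### Proof of Theorem 3

Take the solution given by Proposition 4, with $L$ large. Constants may now depend on $d$.

**Step 1: eliminating the charge roots.** The function $Y/L$ has derivative at least $c$. Its derivatives of each fixed positive order are bounded, and $Y(k+2\pi)=Y(k)+L$.

Exactly $L$ points of $(-\pi,\pi]$ satisfy $Y\in I_1+\mathbb Z$. They are the $k_j$, together with $\pi$ when $h=1$. Apply the periodic trapezoidal rule in the variable $Y/L$. For each fixed smooth $2\pi$-periodic $g$ it gives

$$\sum_jg(k_j)=\int_{-\pi}^\pi gY'\,dk-h\,g(\pi)+O(L^{-2}).\tag{12}$$

If $g$ is a function of $\sin k$, the integral equals $\frac L{2\pi}\int g$.

Taking $g=-2\cos k$ gives $E_L(N,M)=-\int w\varphi'-2h+O(L^{-2})$. Put $\varepsilon=s*w$. By (5),

$$\int w\varphi'=\sum_j(R*w)(\sin k_j)+\int\varepsilon'W .$$

A second use of (12) gives

$$E_L(N,M)=Le_1-h\mu-\int\varepsilon'W+O(L^{-2}).\tag{13}$$

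**Step 2: oscillation of $W$.** By Lemma 5, $\|W\|\le C$. Let $x_0,b$ be as in its proof, and put $p(x)=Le^{-\kappa|x|}$, so that $p(x_0)\asymp1$.

Since $F$ is constant on $(b,x_0)$, we have $Z(x_0)-Z(b)\le C$. By (6), $p(b)\asymp1$, and therefore $b=\kappa^{-1}\log L+O(1)$. On $[-b,b]$, (5) and (6) give

$$Z'\ge cp,\qquad|Z^{(j)}|\le Cp\quad(j=1,2,3).$$

On this interval $W=\beta_1(Z)$ almost everywhere, where $\beta_1(y)$ is the fractional part of $y-J_1$, minus $\frac12$. Let $\beta_2,\beta_3$ be the successive periodic primitives of $\beta_1$ with mean zero.

Suppose that $|g^{(j)}|\le\delta p$ on $\mathbb R$ for $j=0,1,2$. We claim that

$$\Big|\int gW\Big|\le C\delta,\qquad\text{and}\qquad\Big|\int gW\Big|\le C\delta L^{-1/2}\ \text{ if }\operatorname{supp}g\subset\{|x|\le\tfrac b2+1\}.\tag{14}$$

The region $|x|>b$ contributes $O(\delta)$. On $[-b,b]$ put $g_1=g/Z'$ and $g_2=g_1'/Z'$. Then

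$$\int_{-b}^bgW=\big[g_1\beta_2(Z)-g_2\beta_3(Z)\big]_{-b}^b+\int_{-b}^bg_2'\,\beta_3(Z).$$

Here $|g_1|\le C\delta$ and $|g_2|+|g_2'|\le C\delta/p$. Both claims follow, since $p(b/2)\asymp L^{1/2}$.

**Step 3: localization.** Fix a smooth $\chi_0$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put

$$\chi(x)=\chi_0(x-b/2),\qquad\chi_c(x)=1-\chi(x)-\chi(-x).$$

By (14), $L\int\chi_c\,\varepsilon'W=O(L^{-1/2})$.

For $x\ge b/2$, $|y|\le1$ and $0\le j\le3$ we have

$$s^{(j)}(x-y)=\frac{(-\kappa)^j}{2u}e^{-\kappa(x-y)}\big(1+O(1/L)\big).$$

Also $\int w(y)e^{\kappa y}dy=4\pi\mathbf I_1(\kappa)/\kappa$, and (12) gives $\sum_je^{\kappa\sin k_j}=L\mathbf I_0(\kappa)+O(1)$. Hence the function $\chi\cdot(L\varepsilon'+2\pi v\,s*dS)$ satisfies the hypothesis of (14) with $\delta=C/L$.

Since $\varepsilon'W$ is even and $s*dS=Z'-R'*W$, we obtain

$$-L\int\varepsilon'W=4\pi v\Big(\int\chi WZ'-\int\chi W\,(R'*W)\Big)+O(L^{-1/2}).\tag{15}$$

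**Step 4: the two integrals.** The following use of antisymmetry is analogous to the dilogarithm trick of [KBP].

At each root, $W$ jumps from $\frac12$ to $-\frac12$. So $W^2/2$ has an absolutely continuous version, with derivative $WZ'$. Also $W(\infty)=d$. Thus

$$\int\chi WZ'=\frac{d^2}2-\frac12\int\chi'W^2=\frac{d^2}2-\frac1{24}+O(L^{-1/2}).$$

The last step is one integration by parts, using that $\beta_1^2$ has mean $\frac1{12}$.

For the second integral put $V=\chi W$, and split $W=V+\chi_cW+\chi(-\cdot)W$ inside the convolution.

- The last piece contributes at most $C\int_{x>b/2}\int_{y<-b/2}|R'(x-y)|\,dy\,dx=O(1/b)$.
- For the middle piece, integrate by parts once in $y$, using $W=(\beta_2(Z))'/Z'$. Its contribution is at most
$$C\int_{\mathbb R}\int_{|y|\le b/2+1}\frac{(|R'|+|R''|)(x-y)}{p(y)}\,dy\,dx=O(L^{-1/2}).$$
- For the first piece, $R'$ is odd, so
$$\int_{-\infty}^TV\,(R'*V)=\int_{x<T}\int_{y>T}V(x)R'(x-y)V(y)\,dy\,dx .$$
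By dominated convergence, this tends to $d^2\int_{-\infty}^0R=d^2/4$ as $T\to\infty$.

So (15) equals $\pi v(d^2-\frac16)+O(1/\log L)$. Insert this in (13) and use Lemma 2. ∎

### Proof of Theorem 1

When $\tau_\uparrow=\tau_\downarrow$, the Hamiltonian is $SU(2)$ invariant. The lowest energy of $N$ electrons is then attained at $M=\lfloor N/2\rfloor$. By Lemma 1 and Theorem 3, for $N=L-h$ and any such $\tau$ it equals $Le_1-h\mu+O(1/L)$.

The transformation $c_{x\eta}\mapsto(-1)^xc_{x\eta}^\dagger$ maps the periodic problem with $L+j$ electrons to the problem with $L-j$ electrons and $\tau_\eta=(-1)^L$, with an added constant $jU$. Thus $E_L^{\rm per}(L+1)=Le_1-\mu+U+O(1/L)$. The gap is therefore

$$U-2\mu+O(1/L)=\Delta+O(1/L).$$

For $n\le1$, Theorem 2 and Lemma 1 give $e(n)=e(n,n/2)$. In this case $B=\infty$ by (11), so $W_*=0$ and $\varphi_*'=R*dS_*$. Therefore

$$-2\int_{-\pi}^\pi\rho\cos k\,dk=-\int w\varphi_*'=-\int_{-Q}^Q(R*w)(\sin k)\,\rho(k)\,dk .$$

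It follows that

$$e(n)=e_1+\int_Q^{2\pi-Q}\big[(R*w)(\sin k)+2\cos k\big]\rho(k)\,dk .$$

This interval has $\rho$-mass $1-n$. Its length is $O(1-n)$, because $\rho\ge c$. The bracket equals $-\mu+O((k-\pi)^2)$. Hence $e(n)=e_1-\mu(1-n)+O((1-n)^3)$.

For $n>1$, use $e(n)=e(2-n)+U(n-1)$. ∎

## 6. Proof of Proposition 4

The case $M=0$ is that of free fermions, so assume $M\ge1$. We continue a solution from $U=\infty$ along an algebraic curve, a strategy due to [YY] and used in [G].

Put $\gamma=1/u$, $\xi_j=\gamma\sin k_j$ and $\lambda_\alpha=\gamma\Lambda_\alpha$. Equations (2) become

$$Lk_j+\sum_\alpha\theta(\xi_j-\lambda_\alpha)=2\pi I_j,\tag{16}$$

$$\sum_j\theta(\lambda_\alpha-\xi_j)-\sum_\beta\theta\big(\tfrac12(\lambda_\alpha-\lambda_\beta)\big)=2\pi J_\alpha.\tag{17}$$

They make sense for all real $\gamma$.

### 6.1 Quoted facts about the XXX chain

Let $\Pi_{ij}$ exchange two tensor factors $\mathbb C^2$, and let $\tau_j=\operatorname{diag}(\tau_\uparrow,\tau_\downarrow)$ act on factor $j$. With an auxiliary factor $0$, put $\mathsf L_j(x)=x-\xi_j-i+2i\Pi_{0j}$ and

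$$\mathsf L_N(x)\cdots\mathsf L_1(x)=\begin{pmatrix}\mathsf A(x)&\mathsf B(x)\\\mathsf C(x)&\mathsf D(x)\end{pmatrix},\qquad\mathsf T=\tau_\uparrow\mathsf A+\tau_\downarrow\mathsf D .$$

Let $\Omega$ be the all-up vector, and put $\Phi=\prod_\alpha\mathsf B(\lambda_\alpha)\Omega$ and $\mathsf q(x)=\prod_\alpha(x-\lambda_\alpha)$.

Exponentiating (17) gives the Bethe equations of $\mathsf T$, because $\tau_\uparrow/\tau_\downarrow=(-1)^N$. For a real solution with distinct $\lambda_\alpha$ we use the following standard results. They hold for arbitrary vacuum eigenvalues, and hence for diagonal twists.

**(F1) Algebraic Bethe ansatz** [KBI]. We have $\mathsf T(x)\Phi=\mathsf t(x)\Phi$, where

$$\mathsf t(x)=\tau_\uparrow\prod_j(x-\xi_j+i)\,\frac{\mathsf q(x-2i)}{\mathsf q(x)}+\tau_\downarrow\prod_j(x-\xi_j-i)\,\frac{\mathsf q(x+2i)}{\mathsf q(x)} .$$

For $\xi=0$, the operator $2i\,\mathsf T(i)^{-1}\mathsf T'(i)$ is the Heisenberg Hamiltonian $\mathsf H=\sum_{j<N}\Pi_{j,j+1}+\tau_1\Pi_{1N}\tau_1$.

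**(F2) Slavnov's formula** [Sl; see also KMT]. Let $y_1,\dots,y_M$ be distinct and different from the $\lambda_\beta$. Up to a nonzero factor,

$$\Big\langle\Omega,\prod_\alpha\mathsf C(y_\alpha)\Phi\Big\rangle=\frac{\det\big(\partial\mathsf t(y_\alpha)/\partial\lambda_\beta\big)}{\det\big(1/(y_\alpha-\lambda_\beta)\big)} .$$

**(F3) The Gaudin–Korepin formula** [Kor]. Let $\mathsf G$ be the Jacobian of the left side of (17) with respect to $\lambda$. For $\xi=0$,

$$\langle\Phi,\Phi\rangle=2^M\prod_\alpha(1+\lambda_\alpha^2)^N\prod_{\alpha<\beta}\Big(1+\frac4{(\lambda_\alpha-\lambda_\beta)^2}\Big)\det\mathsf G .$$

### 6.2 The wave function

We recall the nested Bethe ansatz [Y, LW68], in order to check it for our boundary condition. Take a solution of (16)–(17) with ordered $\lambda$ and $\gamma>0$. Put $z_j=e^{ik_j}$ and $E=-2\sum_j\cos k_j$. For permutations $P$ define

$$A_{\rm id}=\Phi,\qquad A_{P\circ(j,j+1)}=\mathsf Y_j(\xi_{P(j)}-\xi_{P(j+1)})A_P,\qquad\mathsf Y_j(\xi)=\frac{2i+\xi\Pi_{j,j+1}}{2i+\xi}.$$

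The Yang–Baxter equation and $\mathsf Y_j(\xi)\mathsf Y_j(-\xi)=1$ make this definition consistent. They also show that $A_P$ satisfies the eigenvalue equation in (F1), with the $\xi_j$ permuted by $P$. Set

$$f(x)=\sum_P\operatorname{sgn}(P)A_P\prod_jz_{P(j)}^{x_j}.$$

Let $\Psi=f$ for $x_1\le\dots\le x_N$, and extend $\Psi$ antisymmetrically in position and spin. This is consistent at $x_j=x_{j+1}$, because $\mathsf Y_j$ is the identity on the triplet.

We check that $H\Psi=E\Psi$. Where three coordinates coincide, both sides vanish by antisymmetry. At any other ordered point, their difference is the sum, over pairs $x_j=x_{j+1}$, of

$$f(x+\mathbf e_j)+f(x-\mathbf e_{j+1})+\Pi_{j,j+1}\big(f(x+\mathbf e_{j+1})+f(x-\mathbf e_j)\big)+Uf(x).$$

Group $A=A_P$ with $A'=A_{P\circ(j,j+1)}$, and put $\xi=\xi_{P(j)}-\xi_{P(j+1)}$. The triplet part vanishes because $A=A'$ there. The singlet part is proportional to $i\xi(A+A')+2(A-A')$, which vanishes because $A'=\frac{2i-\xi}{2i+\xi}A$ there.

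Moving the first particle to the last place shows that the boundary condition holds provided

$$z_{P(1)}^L\,\tau_1X_{1N}\cdots X_{12}A_P=A_P,\qquad X_{1j}=\frac{\xi_{P(1)}-\xi_{P(j)}+2i\Pi_{1j}}{\xi_{P(1)}-\xi_{P(j)}+2i}.$$

The operator $\tau_1X_{1N}\cdots X_{12}$ is the permuted transfer matrix at $x=\xi_{P(1)}+i$, divided by $\prod_j(\xi_{P(1)}-\xi_j+2i)$. By (F1) the condition becomes

$$z_j^L\,\tau_\uparrow\prod_\alpha\frac{\xi_j-\lambda_\alpha-i}{\xi_j-\lambda_\alpha+i}=1 .$$

This follows from (16), since $\frac{x-i}{x+i}=-e^{i\theta(x)}$. So $E$ is an eigenvalue of $H$ whenever $\Psi\ne0$ on the ring.

### 6.3 The point $U=\infty$

**An a priori bound.** Ordered solutions $\lambda$ of (17) stay bounded when $\xi$ stays bounded. This remains true, uniformly, if the sum over $\beta$ is multiplied by a factor in $[0,1]$.

To see this, suppose that along a subsequence the top $p\ge1$ roots tend to $+\infty$ while the others stay bounded above. Sum the equations of these $p$ roots. Their mutual terms cancel, and in the limit

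$$\pi pN\le2\pi p(M-p).$$

This contradicts $N\ge2M$. Escape to $-\infty$ is excluded in the same way.

**Lemma 7.** *At $\xi=0$, equation (17) has exactly one ordered real solution $\lambda^0$. It is symmetric, its Bethe vector $\Phi^0$ is nonzero, and $\det\mathsf G>0$ there.*

*Proof.* Take any ordered solution. Suppose $\sum_\beta a_\beta\,\partial\mathsf t/\partial\lambda_\beta\equiv0$. Put

$$\mathsf r(x)=\sum_\beta\frac{a_\beta}{x-\lambda_\beta},\qquad\mathsf w(x)=\mathsf q(x+i)\mathsf q(x-i)\big(\mathsf r(x+i)-\mathsf r(x-i)\big).$$

Then $\mathsf w$ is a polynomial of degree at most $2M-2<N$. The assumed relation reads

$$\tau_\uparrow(x+i)^N\mathsf w(x-i)=\tau_\downarrow(x-i)^N\mathsf w(x+i).$$

So $x^N$ divides $\mathsf w$, and hence $\mathsf w=0$. Then $\mathsf r$ is periodic and vanishes at infinity, so all $a_\beta=0$.

Thus the functions $\partial\mathsf t/\partial\lambda_\beta$ are linearly independent, and the determinant in (F2) is nonzero for suitable $y_\alpha$. Hence $\Phi\ne0$, and (F3) gives $\det\mathsf G>0$.

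Now turn off the sum over $\beta$ in (17) by a factor in $[0,1]$. Solutions stay bounded. They cannot reach $\lambda_\alpha=\lambda_{\alpha+1}$, because $J_\alpha\ne J_{\alpha+1}$. The final system $N\theta(\lambda_\alpha)=2\pi J_\alpha$ has Brouwer degree $1$ on the ordered chamber.

The original system therefore has degree $1$, and each of its solutions has local degree $+1$. So it has exactly one solution. Symmetry follows from uniqueness. ∎

At $\gamma=0$, equation (16) now gives $k_j^0=2\pi I_j/L$. The Jacobian of the full system is block triangular and invertible there. So there is a locally unique analytic solution $(k(\gamma),\lambda(\gamma))$ for small complex $\gamma$. For real $\gamma$ it is real, ordered and symmetric.

At $\gamma=0$ all $A_P$ equal $\Phi^0$. The Vandermonde formula gives, up to a nonzero constant,

$$\Psi(x)=\prod_{j<l}\sin\frac{\pi(x_l-x_j)}L\ \Phi^0\qquad(1\le x_1\le\dots\le x_N\le L).\tag{18}$$

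Since $N\le L$, it follows that $\Psi\ne0$ for small $\gamma$.

### 6.4 Continuation to all $U$

The exponentiated equations, with denominators cleared, define a complex algebraic set in the variables $(\gamma,\cos k_j,\sin k_j,\lambda_\alpha)$. Near our initial point it is a smooth curve. Let $\Gamma$ be the irreducible component through that point. It is the Zariski closure of the real arc just constructed, so it is a curve defined over $\mathbb R$.

The real points of the normalization of $\Gamma$ form a real-analytic one-manifold without boundary, which maps properly to $\Gamma$. Exactly one point lies over the initial point. Its connected component is a line or a circle. Parametrize this component analytically by $\zeta\in\mathbb R$, periodically in the case of a circle, with $\zeta=0$ initial and $\gamma'(0)>0$.

Lift the $k_j$ analytically. By the identity theorem, (16), (17) and symmetry hold for all $\zeta$. Two $k_j$, or two $\lambda_\alpha$, never coincide, because their quantum numbers differ. Also $k_N=\pi$ would give $L=N-1$, by (16) and symmetry. So the solution remains ordered, with $|k_j|<\pi$.

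By Lemma 7, $\gamma$ has exactly one zero on the component, and it changes sign there. This is impossible on a circle. So the component is a line, and $\gamma>0$ for $\zeta>0$. Properness and the a priori bound force $\gamma\to\infty$ as $\zeta\to\infty$. The curve therefore contains an admissible solution for every $U=4/\gamma>0$.

The function $\det(H-E)$ is analytic for $\zeta>0$. It vanishes for small $\zeta>0$, so it vanishes identically. Thus $E(\zeta)$ is always an eigenvalue.

By Lemma 1 the lowest eigenvalue is simple. So the set of $\zeta>0$ at which $E(\zeta)$ is the lowest eigenvalue is both open and closed. It remains to show that this set is nonempty.

### 6.5 Long rings

First suppose $L\ge4N$. Then (16) gives $|k_j|\le3\pi/8$. Let $\zeta\to\infty$, so that $U\to0$. Along a subsequence, $k_j\to k_j^*$ and $\Lambda_\alpha\to\Lambda_\alpha^*\in[-\infty,\infty]$.

Put $N_\uparrow=N-M$ and $N_\downarrow=M$. The momenta of the ground state at $U=0$ are $\frac\pi L(N_\eta+1-2l)$, for $1\le l\le N_\eta$. Let $\Sigma_0(r)$ be the sum of the $r$ largest of these, and $\Sigma(r)$ the sum of the $r$ largest $k_j^*$.

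Suppose $k^*_{N-r}<k^*_{N-r+1}$. Choose a number strictly between their sines and different from all $\Lambda^*_\alpha$. Let $p$ of the $\Lambda_\alpha^*$ exceed it. Add the top $r$ equations (16) and the top $p$ equations (17). The terms coupling two selected roots cancel, and each remaining $\theta$ tends to $\pi$. With $q=r-p$, we get

$$\begin{aligned}\frac L\pi\Sigma(r)&=r(N-r)+2p(M-p)-r(M-p)-p(N-r)\\&=q(N_\uparrow-q)+p(M-p).\end{aligned}$$

If $0\le q\le N_\uparrow$, this says that $\Sigma(r)$ is the sum of the top $q$ up-spin and the top $p$ down-spin free momenta. If $q<0$, replacing $(q,p)$ by $(q+1,p-1)$ increases the last expression. If $q>N_\uparrow$, replacing it by $(q-1,p+1)$ does so. Both moves keep $0\le p\le M$. In all cases $\Sigma(r)\le\Sigma_0(r)$.

Both sums vanish at $r=0$ and $r=N$. Between the values of $r$ considered, $\Sigma$ is linear and $\Sigma_0$ is concave. So $\Sigma\le\Sigma_0$ throughout; that is, the free momenta majorize $k^*$.

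Since $-\cos$ is convex on $[-\pi/2,\pi/2]$, the limit of $E(\zeta)$ is at most the free ground-state energy. That eigenvalue is simple. Hence $E(\zeta)$ is the lowest eigenvalue for some large $\zeta$, and therefore for all $\zeta>0$.

### 6.6 All rings

For a spin word $\eta=(\eta_1,\dots,\eta_N)$ put

$$\epsilon(\eta)=(-1)^{\#\{j<l\,:\ \eta_j=\downarrow,\ \eta_l=\uparrow\}} .$$

For $x_1<\dots<x_N$, the coefficient of $\Psi$ in the standard basis is $\epsilon(\eta)\Psi_\eta(x)$, up to a common constant.

Take $L\ge4N$ and let $\gamma\downarrow0$. By §6.5, Lemma 1 and (18), we may multiply $\Phi^0$ by a phase so that $\epsilon(\eta)\Phi^0_\eta\ge0$ for all $\eta$.

After conjugation by $\epsilon$, the matrix $\mathsf H$ is irreducible in our sector and has nonpositive off-diagonal entries. For the boundary exchange, the sign is $(-1)^{N-1}\tau_\uparrow\tau_\downarrow=-1$. By (F1), $\Phi^0$ is an eigenvector of $\mathsf H$. Hence $\epsilon(\eta)\Phi^0_\eta>0$ for every word with $M$ down spins.

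The vector $\Phi^0$ does not depend on $L$. So for *every* $L\ge N$, the vector (18) has strictly positive coefficients on all configurations without double occupancy.

In the normalized positive ground state, $U\langle\sum_xn_{x\uparrow}n_{x\downarrow}\rangle\le4N$, by comparison with a state without double occupancy. As $U\to\infty$, every limit point of these ground states is therefore a nonnegative unit vector supported on those configurations. It is not orthogonal to (18).

So for some small $\gamma>0$, the eigenvector $\Psi$ is not orthogonal to the ground state, and $E$ is the lowest eigenvalue. By §6.4 this holds along the whole curve. This proves Proposition 4, and completes the proofs of Theorems 1–3. ∎
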